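\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Isom}{{\rm Isom}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Profinite completions of cusped hyperbolic manifolds]{On profinite completions for cusped hyperbolic manifolds of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

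\begin{abstract}
We show that cusped hyperbolic manifolds of odd dimension with virtually compact special fundamental group are distinguished from each other, up to isometry, by the finite quotients of this group. This applies to all cusped arithmetic hyperbolic manifolds of odd dimension. We transport the scattering operator of Eisenstein cohomology by means of a $p$-adic realization, and recover the Dehn fillings of the group from its support.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For $d\geq 3$, a lattice $\Gamma\subset \Isom(\HH^d)$ determines the orbifold $\Gamma\backslash\HH^d$, by Mostow--Prasad rigidity. A well-known problem asks whether the profinite completion $\wh\Gamma$ already determines the orbifold, or at least its volume (see \cite{R}, \cite{KKRS}).

Most of what is known concerns $d=3$. Wilton and Zalesskii detect hyperbolicity and the cusps \cite{WZ}. Bridson, McReynolds, Reid and Spitler give lattices which are rigid among all finitely generated residually finite groups \cite{BMRS}. Liu proves rigidity up to finite ambiguity \cite{L1}, and deduces the invariance of the volume from a conjecture on $p$-adic regulators \cite{L2}. Xu compares the Dehn fillings of manifolds with isomorphic completions \cite{X}. To our knowledge, Xu has also announced rigidity among all lattices of ${\rm PSL}_2(\C)$, and we claim novelty only for $d\geq 5$. In even dimensions the volume is accessible through the Euler characteristic. In odd dimensions $d\geq 5$ we know of no earlier result recovering either the lattice or its covolume. For lattices in ${\rm PU}(n,1)$, rigidity fails \cite{St}.

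We call a lattice \emph{special} if it is non-uniform and has a subgroup of finite index which is the fundamental group of a compact special cube complex \cite{HW}. Non-uniform arithmetic lattices are special (see \cite{BHW}, \cite[Chapter~15]{W}, \cite{Z}). So are the non-uniform lattices which are commensurable with a right-angled reflection group.

\begin{thm*}[Theorem~\ref{thm-main}]
Let $\Gamma\subset\Isom(\HH^d)$ and $\Lambda\subset\Isom(\HH^{d'})$ be special lattices, where $d,d'\geq 3$ and $d$ is odd. Then every isomorphism $\wh\Gamma\to\wh\Lambda$ is the composition of an inner automorphism and the completion of an isomorphism $\Gamma\to\Lambda$. In particular, if $\wh\Gamma\cong\wh\Lambda$ then the two orbifolds are isometric.
\end{thm*}

It follows that $\Out(\wh\Gamma)=\Out(\Gamma)$ (Corollary~\ref{cor-out}), and that the covolume is a profinite invariant of special lattices in every dimension $d\geq 3$ (Corollary~\ref{cor-volume}).

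Let us describe the proof. For $d=2r+1$ and a suitable representation $W$, the $r$-th cohomology of the boundary splits into two parts. By Harder's method \cite{H}, the classes which extend to the manifold form the graph of an operator $\Theta$ from one part to the other. This operator is an absolutely convergent sum over double cosets in $\Gamma$, and its terms are non-zero. After replacing $W$ by a $p$-adic representation, the graph depends only on $\wh\Gamma$. Therefore $\Theta$ can also be computed from finitely many matrices over the group ring of $\Lambda$. An argument with von Neumann dimensions then shows that, after Dehn filling, the support of $\Theta$ lies in $\Lambda$. Thus $\Gamma$ and $\Lambda$ have the same deep Dehn fillings, and we conclude by a theorem of Dahmani and Guirardel \cite{DG}.

\section{Boundary cohomology and the scattering operator}

\subsection{The cohomology of a horosphere}

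\subsubsection{}
Let $r\geq 1$ and $d=2r+1$. We equip $V=\R e_+\oplus\R^{2r}\oplus\R e_-$ with the symmetric bilinear form which is standard on $\R^{2r}$, and for which $e_\pm$ are isotropic, orthogonal to $\R^{2r}$, and satisfy $(e_+,e_-)=-1$. We identify $\HH^d$, up to scaling, with the sheet of $\{(v,v)=-2\}$ through $o=e_++e_-$. Then $\Isom(\HH^d)$ is the stabilizer of this sheet in $O(V)$.

For $u,v\in\R^{2r}$ and $t>0$ we set
\begin{gather*}
n(u)e_+=e_+,\quad n(u)v=v+(u,v)e_+,\quad n(u)e_-=e_-+u+\tfrac12(u,u)e_+,\\
a(t)e_\pm=t^{\pm1}e_\pm,\quad a(t)v=v,\qquad we_\pm=e_\mp,\quad wv=v.
\end{gather*}
We denote by $U$ the group of all $n(u)$ and by $\mathfrak u$ its Lie algebra. Note that $a(t)n(u)a(t)^{-1}=n(tu)$. In the coordinates $(u,y)\mapsto n(u)a(y)o$ on $\HH^d$ we have
\begin{equation}\label{eq-inversion}
w(u,y)=\frac{(u,y)}{\frac12|u|^2+y^2}.
\end{equation}
An isometry which does not normalize $U$ can be written as
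\begin{equation}\label{eq-bruhat}
g=n(u_1)\,w\,a(t)\,m\,n(u_2),\qquad m\in O(2r).
\end{equation}

\subsubsection{}
Fix an integer $k>r$. We define
$$
W\subset\Bigl(\bigwedge\nolimits^{r+1}V_\C\Bigr)^{\otimes k}
$$
to be the span of the tensors $(v_0\wedge\dots\wedge v_r)^{\otimes k}$, where $v_0,\dots,v_r$ span a totally isotropic subspace. This is a self-dual representation of $O(V)$, defined over $\Q$. Its restriction to $SO(V)$ is the sum of the irreducible representations with highest weights $(k,\dots,k,\pm k)$.

An isometry $g$ acts on $W$-valued differential forms on $\HH^d$ by $g\omega=g\cdot(g^{-1})^*\omega$. Choose a Hermitian norm on $W$ which is invariant under the stabilizer of $o$, and use the norm $v\mapsto|g^{-1}v|$ at the point $go$. The resulting pointwise norm of forms satisfies $|g\omega|(gx)=|\omega|(x)$.

The complex $\bigwedge^\bullet\mathfrak u^\vee\otimes W$ consists of the $U$-invariant forms on $U$, and we pull these back to $\HH^d$ via $(u,y)\mapsto u$. We set
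$$
H=H^r(\mathfrak u,W).
$$
This is also the $r$-th cohomology of the $U$-invariant forms on $\HH^d$. For a lattice $P\subset U$, averaging over the torus $U/P$ gives $H^r(P,W)=H$.

\begin{lemma}\label{lemma-kostant}
There is a decomposition $H=H^+\oplus H^-$ into subspaces of equal dimension such that $a(t)$ acts on $H^\pm$ by $t^{-r\mp k}$. Every class in $H^+$ has a unique representative $\omega\in\bigwedge^r\mathfrak u^\vee\otimes W$ with $a(t)\omega=t^{-r-k}\omega$. It satisfies
\begin{equation}\label{eq-growth}
|\omega|(u,y)=y^{r+k}\,|\omega|(o).
\end{equation}
\begin{proof}
We use Kostant's theorem \cite{K}. The sum of the highest weight and the half-sum of the positive roots is $(k+r,\dots,k+1,\pm k)$. There are two minimal coset representatives of length $r$. They move the last entry to the first place, with the two possible signs. Hence the weights of $a(t)$ on $H$ are $-r\pm k$. Poincar\'e duality $H\times H\to\bigwedge^{2r}\mathfrak u^\vee_\C$ identifies $H^-$ with the dual of $H^+$.

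The weights on $\bigwedge^{r-1}\mathfrak u^\vee\otimes W$ are at least $1-r-k$. Thus there is no non-zero coboundary of weight $-r-k$, which gives uniqueness. Finally, \eqref{eq-growth} follows from the equivariance of the norm.
\end{proof}
\end{lemma}

In the following we identify $H^+$ with this space of closed forms. By homogeneity, their covariant derivatives satisfy a formula like \eqref{eq-growth} as well.

\subsection{The intertwining integral}

\begin{definition}
Fix a Haar measure on $U$. For an isometry $g$ which does not normalize $U$ we define
$$
\theta(g):H^+\to H,\qquad \omega\mapsto\Bigl[\int_U n(u)g\omega\,du\Bigr].
$$
\end{definition}

In view of \eqref{eq-inversion}, \eqref{eq-bruhat} and \eqref{eq-growth}, the integrand and its derivatives are $O((1+|u|^2)^{-r-k})$ on compact sets. Hence the integral is a closed $U$-invariant form.

\begin{proposition}\label{prop-theta}
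The map $\theta(g)$ depends only on $UgU$, takes values in $H^-$, and is not zero.
\begin{proof}
With the notation of \eqref{eq-bruhat} we have $\theta(g)=\theta(w)\circ a(t)m$, and $a(t)m$ is an automorphism of $H^+$. Therefore it suffices to consider $g=w$. The equality
$$
a(t)\int_U n(u)w\omega\,du=\int_U n(tu)\,w\,a(t)^{-1}\omega\,du=t^{k-r}\int_U n(u)w\omega\,du
$$
shows that the image lies in $H^-$.

For the non-vanishing, choose a basis $f_1,\dots,f_r$ of a totally isotropic subspace of $\C^{2r}$ with $(f_i,\bar f_j)=\delta_{ij}$. We write $u=\sum_i(z_i\bar f_i+\bar z_if_i)$, so that $\frac12|u|^2=|z|^2$. The vector
$$
\xi(z):=n(u)(e_-\wedge f_1\wedge\dots\wedge f_r)
=\Bigl(e_-+\sum_i z_i\bar f_i\Bigr)\wedge\bigwedge_{i=1}^r(f_i+z_ie_+)
$$
is holomorphic in $z$. Thus $\omega=\xi(z)^{\otimes k}dz_1\wedge\dots\wedge dz_r$ is closed, and it belongs to $H^+$. Its complex conjugate $\bar\omega$ is also closed and $U$-invariant. We use the bilinear form induced by $(\,,)$ to multiply the coefficients. Up to a non-zero constant, the cup product of $\theta(w)\omega$ and $[\bar\omega]$ is
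\begin{equation}\label{eq-cup}
\int_{y=1}(w\omega\wedge\bar\omega).
\end{equation}

On the horosphere $y=1$ we have $w\omega=(w\xi(z'))^{\otimes k}dz'_1\wedge\dots\wedge dz'_r$, with $z'=z/(1+|z|^2)$. The Gram matrix of the factors of $w\xi(z')$ against those of $\overline{\xi(z)}$ is block diagonal, with blocks $-1+\sum_iz_i'\bar z_i$ and $(\delta_{ij}-z'_i\bar z_j)_{ij}$. Hence
$$
\bigl(w\xi(z'),\overline{\xi(z)}\bigr)=-\Bigl(1-\sum_iz_i'\bar z_i\Bigr)^2=-(1+|z|^2)^{-2}.
$$
Moreover, $\det(\partial z'_i/\partial z_j)=(1+|z|^2)^{-r-1}$. Therefore \eqref{eq-cup} is a non-zero multiple of the integral of $(1+|z|^2)^{-2k-r-1}$ over $\C^r$, which is positive.
\end{proof}
\end{proposition}

\subsection{The scattering operator}

\begin{definition}
A non-uniform lattice is called \emph{toral} if it is torsion free, preserves the orientation, and its cusp subgroups consist of unipotent elements.
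\end{definition}

We use this notion in all dimensions. Every non-uniform lattice has a toral subgroup of finite index, for instance an orientation preserving neat subgroup.

\subsubsection{}
Let $\Gamma\subset\Isom(\HH^d)$ be toral, and let $P_1,\dots,P_s$ represent the conjugacy classes of cusp subgroups. Each $P_i$ is a lattice in a conjugate $U_i$ of $U$, and we normalize the Haar measure by ${\rm vol}(U_i/P_i)=1$. By conjugation we obtain decompositions
$$
H_i:=H^r(P_i,W)=H_i^+\oplus H_i^-,
$$
and maps
$$
\theta_{ij}(\gamma):H_j^+\to H_i^-,\qquad\omega\mapsto\Bigl[\int_{U_i}u\gamma\omega\,du\Bigr].
$$
They are defined for all $\gamma\in\Gamma$, except when $i=j$ and $\gamma\in P_i$. In this case we call the double coset $P_i\gamma P_j$ \emph{trivial} and set $\theta_{ij}(\gamma)=0$. For a non-trivial double coset, Proposition~\ref{prop-theta} shows that $\theta_{ij}(\gamma)$ is non-zero and depends only on $U_i\gamma U_j$.

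\subsubsection{}
Let $Q$ be a finite quotient of $\Gamma$, acting on $\C[Q]$ by left multiplication. We denote by $\epsilon_i\in\C[Q]$ the average of the elements in the image of $P_i$. Since $P_i$ is abelian and unipotent on $W$, the twist of $W$ by a non-trivial character of $P_i$ has no cohomology. Thus
\begin{equation}\label{eq-boundary}
H^r(P_i,W\otimes\C[Q])=H_i\otimes\epsilon_i\C[Q].
\end{equation}
The next proposition is an instance of Harder's construction \cite{H}. We include the proof because we need the formula for all $Q$.

\begin{proposition}\label{prop-scattering}
The sums $\sum_{\gamma\in P_i\backslash\Gamma/P_j}\|\theta_{ij}(\gamma)\|$ are finite. For every finite quotient $Q$, the image of
$$
H^r(\Gamma,W\otimes\C[Q])\to\bigoplus_iH_i\otimes\epsilon_i\C[Q]
$$
is the graph of the map
$$
\Theta:\bigoplus_jH_j^+\otimes\epsilon_j\C[Q]\to\bigoplus_iH_i^-\otimes\epsilon_i\C[Q]
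$$
with components
\begin{equation}\label{eq-Theta}
\Theta_{ij}=\sum_{\gamma\in P_i\backslash\Gamma/P_j}\theta_{ij}(\gamma)\otimes\epsilon_i\gamma\epsilon_j.
\end{equation}
\begin{proof}
Let $\omega\in H_j^+$. By \eqref{eq-growth}, the function $\sum_{\gamma\in\Gamma/P_j}|\gamma\omega|$ is a classical Eisenstein series with exponent $r+k>d-1$. It converges locally uniformly. For a non-trivial double coset we have $P_i\cap\gamma P_j\gamma^{-1}=1$. Integrating over the compact torus $P_i\backslash U_ix$, for a point $x\in\HH^d$, we get
$$
\sum_{P_i\gamma P_j\text{ non-trivial}}\ \int_{U_i}|\gamma\omega|(ux)\,du<\infty.
$$
This implies the first claim.

For $\phi\in\epsilon_j\C[Q]$ the series
$$
\mathcal E=\sum_{\gamma\in\Gamma/P_j}\gamma\omega\otimes\gamma\phi
$$
converges with its derivatives and defines a closed $\Gamma$-invariant form. Its class in \eqref{eq-boundary} is computed by applying $\epsilon_i$ and averaging over $U_i/P_i$. Collecting the terms in each double coset, we find
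$$
\delta_{ij}\,\omega\otimes\phi+\sum_{\gamma\in P_i\backslash\Gamma/P_j}\theta_{ij}(\gamma)\omega\otimes\epsilon_i\gamma\phi.
$$
Hence the image contains the graph of $\Theta$.

By Lemma~\ref{lemma-kostant}, the graph has half the dimension of $\bigoplus_iH_i\otimes\epsilon_i\C[Q]$. The same holds for the image, by Poincar\'e--Lefschetz duality for the self-dual local system $W\otimes\C[Q]$ on the compact core of $\Gamma\backslash\HH^{2r+1}$. Therefore they are equal.
\end{proof}
\end{proposition}

\subsection{A criterion for the support of an operator}

\subsubsection{}
Let $\Delta$ be a finitely generated group, and let $\Delta_1\supset\Delta_2\supset\cdots$ be normal subgroups of finite index with trivial intersection. We set $Q_\nu=\Delta/\Delta_\nu$. A matrix $T$ over $\ell^1(\Delta)$ acts by left convolution on columns with entries in $\ell^2(\Delta)$, and on columns with entries in $\C[Q_\nu]$. We denote the kernels by $\ker T$ and $\ker_\nu T$, respectively. We write $\dim_\Delta$ for the von Neumann dimension, which is additive and faithful \cite[Chapter~1]{Lu}, and $\dim_\nu=|Q_\nu|^{-1}\dim_\C$.

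We have Kazhdan's inequality
\begin{equation}\label{eq-kazhdan}
\limsup_\nu\ \dim_\nu\ker_\nu T\leq\dim_\Delta\ker T.
\end{equation}
Indeed, the norms of all these operators are bounded in terms of the $\ell^1$-norms of the entries. For $f\in\ell^1(\Delta)$ the normalized trace on $\C[Q_\nu]$ is $\sum_{\delta\in\Delta_\nu}f(\delta)$, which tends to $f(1)$. Hence the spectral measures of $T^*T$ converge weakly, and \eqref{eq-kazhdan} follows because $\{0\}$ is closed.

If the entries of $T$ lie in $\C[\Delta]$, then
\begin{equation}\label{eq-lueck}
\lim_\nu\ \dim_\nu\ker_\nu T=\dim_\Delta\ker T.
\end{equation}
This is L\"uck's approximation theorem, extended to complex coefficients by Jaikin-Zapirain \cite{J}.

\begin{proposition}\label{prop-support}
Let $L\subset\Delta$ be a subgroup. Let $D,B^+,B^-$ be matrices over $\C[L]$ with the same number of columns, and let $\epsilon$ be a self-adjoint idempotent $b\times b$ matrix over $\C[L]$ with $\epsilon B^+=B^+$. Let $\Theta$ be a matrix over $\ell^1(\Delta)$ with $\Theta\epsilon=\Theta$. Suppose that for all $\nu$:
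\begin{enumerate}
\item $B^+(\ker_\nu D)=\epsilon\,\C[Q_\nu]^b$,
\item $B^-=\Theta B^+$ on $\ker_\nu D$.
\end{enumerate}
Then the entries of $\Theta$ are supported on $L$.
\begin{proof}
Let $T$ be the matrix obtained by placing $D$ above $B^--\Theta B^+$. By (2) we have $\ker_\nu T=\ker_\nu D$. Applying \eqref{eq-kazhdan} to $T$ and \eqref{eq-lueck} to $D$ gives $\dim_\Delta\ker T\geq\dim_\Delta\ker D$. Since $\ker T\subset\ker D$, the two kernels agree. In other words, $B^-=\Theta B^+$ on $\ker D$.

Next, we apply \eqref{eq-lueck} to $D$, to the matrix obtained by placing $D$ above $B^+$, and to $1-\epsilon$. By (1) and additivity,
$$
\dim_\Delta\overline{B^+(\ker D)}=\dim_\Delta\epsilon\,\ell^2(\Delta)^b.
$$
Thus $B^+(\ker D)$ is dense in $\epsilon\,\ell^2(\Delta)^b$.

Let $\pi$ be the orthogonal projection from $\ell^2(\Delta)$ to $\ell^2(L)$. It commutes with left convolution by $\C[L]$, and therefore preserves $\ker D$. For $z\in\ker D$ we get
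$$
\Theta\pi B^+z=\Theta B^+\pi z=B^-\pi z=\pi B^-z=\pi\Theta B^+z.
$$
By density, $\Theta\pi=\pi\Theta$ on the image of $\epsilon$. Both sides vanish on the image of $1-\epsilon$, so that $\Theta$ commutes with $\pi$. Evaluating at the columns supported on $1\in L$ proves the claim.
\end{proof}
\end{proposition}

\section{Profinite completions of special lattices}

\subsection{Cusps and Dehn fillings}

\subsubsection{}\label{section-facts}
In this subsection the dimension $d\geq3$ may be even or odd. Let $\Gamma$ be a special toral lattice with cusp subgroups $P_1,\dots,P_s$. It is hyperbolic relative to these subgroups. We denote by $\Pi_i$ the closure of $P_i$ in $\wh\Gamma$. For $n\geq1$ we set $N_n={\rm lcm}(1,\dots,n)$ and define the \emph{Dehn filling}
$$
\Gamma_n=\Gamma/\langle\!\langle P_1^{N_n},\dots,P_s^{N_n}\rangle\!\rangle.
$$
Specialness will be used only through the following known properties.
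\begin{enumerate}
\item[(S1)] The group $\Gamma$ is good: the map $H^*(\wh\Gamma,A)\to H^*(\Gamma,A)$ is bijective for every finite $\Gamma$-module $A$ \cite{HW}, \cite[\S3]{MZ}.
\item[(S2)] For large $n$, the groups $P_i/P_i^{N_n}$ embed into $\Gamma_n$ \cite{O}, and $\Gamma_n$ is virtually special, hence residually finite \cite{W}, \cite{E}. In particular, $\Pi_i=\wh{P_i}\cong\wh\Z^{d-1}$.
\item[(S3)] If $g\in\wh\Gamma$ and $\Pi_i\cap g\Pi_jg^{-1}\neq1$, then $i=j$ and $g\in\Pi_i$ \cite[\S4]{WZ}.
\item[(S4)] Every closed subgroup of $\wh\Gamma$ which is isomorphic to $\wh\Z^2$ is conjugate to a subgroup of some $\Pi_i$. This is a special case of the Tits alternative in \cite{Z}; for $d=3$ see \cite[\S9]{WZ}.
\end{enumerate}

\begin{lemma}\label{lemma-normalizer}
A special toral lattice $\Gamma$ is its own normalizer in $\wh\Gamma$.
\begin{proof}
Suppose that $g$ normalizes $\Gamma$. The cusp subgroups are the maximal abelian subgroups of rank at least $2$, thus $gP_1g^{-1}=\gamma P_j\gamma^{-1}$ for some $j$ and some $\gamma\in\Gamma$. By (S3), $u=\gamma^{-1}g$ lies in $\Pi_1$.

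The group $\Out(\Gamma)$ is finite by Mostow--Prasad rigidity, and the centre of $\wh\Gamma$ is trivial by (S3). Therefore $u^m\in\Gamma$ for some $m\geq1$. Since $P_1$ is maximal abelian, we have $\Gamma\cap\Pi_1=P_1$. But $\Pi_1/P_1\cong(\wh\Z/\Z)^{d-1}$ is torsion free, so that $u\in P_1$.
\end{proof}
\end{lemma}

\subsubsection{}\label{section-setup}
Let $\Lambda\subset\Isom(\HH^{d'})$, $d'\geq 3$, be a second special toral lattice, with cusp subgroups $P'_1,\dots,P'_{s'}$ and closures $\Pi'_j$. Suppose that we are given an isomorphism $\wh\Gamma\cong\wh\Lambda$. We use it to consider $\Gamma$ and $\Lambda$ as dense subgroups of one profinite group $G$.

\begin{lemma}\label{lemma-cusps}
We have $d=d'$ and $s=s'$. After renumbering, there are $g_i\in G$ such that $\Pi_i'=g_i\Pi_ig_i^{-1}$ for all $i$.
\begin{proof}
By (S2) and (S4), each $\Pi'_j$ meets a conjugate of some $\Pi_i$ non-trivially. Since $\Pi'_j$ is abelian, (S3) shows that it is contained in this conjugate. In the same way, each $\Pi_i$ is contained in a conjugate of some $\Pi'_l$. By (S3), the two assignments of indices are inverse to each other and the inclusions are equalities. Comparing ranks gives $d=d'$.
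\end{proof}
\end{lemma}

Let $G_n$ be the quotient of $G$ by the closed normal subgroup generated by the groups $\Pi_i^{N_n}$. By Lemma~\ref{lemma-cusps}, it is the profinite completion of both $\Gamma_n$ and $\Lambda_n$. In view of (S2) we may consider $\Gamma_n$ and $\Lambda_n$ as subgroups of $G_n$ for large $n$. Note that every finite continuous quotient of $G$ factors through $G_n$ for large $n$.

\subsubsection{}
Dahmani and Guirardel show that isomorphisms between the characteristic Dehn fillings of two relatively hyperbolic groups can be lifted. They assume that the groups are non-elementary, have residually finite peripheral subgroups, and do not split over a finite, virtually cyclic or parabolic subgroup relative to the peripheral subgroups. Our lattices satisfy these conditions, because the sphere at infinity is not separated by a set of at most two points. Moreover, $P_i^{N_n}$ is the intersection of the subgroups of index at most $n$ in $P_i$, so that $\Gamma_n$ is the $n$-th characteristic filling. In our situation their result reads as follows.

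\begin{thm}[\cite{DG}]\label{thm-DG}
Suppose that for all large $n$ there is an isomorphism $\varphi_n:\Gamma_n\to\Lambda_n$ which maps the image of each $P_i$ onto a conjugate of the image of $P'_i$. Then there is an isomorphism $\psi:\Gamma\to\Lambda$ which, for infinitely many $n$, induces $\varphi_n$ up to an inner automorphism of $\Lambda_n$.
\end{thm}

\subsection{The $p$-adic realization}

\subsubsection{}
We keep the notation of Section~\ref{section-setup} and Lemma~\ref{lemma-cusps}, and we suppose from now on that $d=2r+1$.

Let $F\subset\R$ be the field generated by the matrix entries of $\Gamma\subset O(V)$; it is finitely generated. By Cassels' embedding theorem \cite{C} there are a prime $p$ and an embedding $F\to\Q_p$ which maps the entries of a finite symmetric generating set into $\Z_p$. Then the inclusion of $\Gamma$ extends to a continuous homomorphism $G\to O(V_{\Q_p})$. We choose an embedding of fields $\Q_p\to\C$ which is the identity on $F$, and obtain
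$$
\rho:G\to O(V_{\Q_p})\subset O(V_\C).
$$
In this way $G$, and hence $\Lambda$, acts on $W$. We do not know at this point that $\rho|_\Lambda$ is related to the hyperbolic structure of $\Lambda$.

The group $\rho(\Pi_i)$ is contained in the Zariski closure $U_{i,\C}$ of $P_i$. In particular, $P'_i$ acts unipotently on $W$. As in \eqref{eq-boundary} we get
\begin{equation}\label{eq-boundary-Lambda}
H^r(P'_i,W\otimes\C[Q])=H^r(P'_i,W)\otimes\epsilon'_i\C[Q],\qquad\epsilon_i'=g_i\epsilon_ig_i^{-1},
\end{equation}
for every finite continuous quotient $Q$ of $G$.

\begin{proposition}\label{prop-transport}
There are isomorphisms $H^r(P'_i,W)\cong H_i$ such that, for every finite continuous quotient $Q$ of $G$, the image of
$$
H^r(\Lambda,W\otimes\C[Q])\to\bigoplus_iH_i\otimes\epsilon'_i\C[Q]
$$
is the graph of the map $\Theta'$ with components $\Theta'_{ij}=g_i\Theta_{ij}g_j^{-1}$.
\begin{proof}
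Let $A$ be a continuous representation of $G$ on a finite dimensional $\Q_p$-vector space, and let $A_0\subset A$ be a stable lattice. The groups $\Gamma$ and $\Lambda$ have finite classifying spaces, so that their cohomology with coefficients in $A_0$ is the limit of the cohomology with coefficients in $A_0/p^m$. By (S1), restriction from continuous cohomology gives isomorphisms
$$
H^r(\Gamma,A)\xleftarrow{\ \cong\ }H^r(G,A)\xrightarrow{\ \cong\ }H^r(\Lambda,A).
$$
Since free abelian groups are good, we also have isomorphisms
\begin{equation}\label{eq-transport}
H^r(P_i,A)\xleftarrow{\ \cong\ }H^r(\Pi_i,A)\xrightarrow{(g_i)_*}H^r(\Pi'_i,A)\xrightarrow{\ \cong\ }H^r(P'_i,A).
\end{equation}
These are compatible with the restriction maps, because $g_i$ acts trivially on $H^r(G,A)$.

We take $A=W_{\Q_p}$ and extend scalars to $\C$ in order to define the isomorphism $H_i\cong H^r(P'_i,W)$. Now let $A=W_{\Q_p}\otimes\Q_p[Q]$. The identifications \eqref{eq-boundary} and \eqref{eq-boundary-Lambda} are induced by the inclusions of $W\otimes\epsilon_i\C[Q]$ and $W\otimes\epsilon'_i\C[Q]$, which are defined over $\Q_p$. Hence \eqref{eq-transport} becomes $x\otimes\phi\mapsto x\otimes g_i\phi$, and the claim follows from Proposition~\ref{prop-scattering}.
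\end{proof}
\end{proposition}

The following lemma shows that the terms of \eqref{eq-Theta} do not cancel in deep fillings. We denote images in $G_n$ by a bar.

\begin{lemma}\label{lemma-no-cancellation}
Let $P_i\gamma_0P_j$ be a non-trivial double coset. Let $S_n\subset P_i\backslash\Gamma/P_j$ be the set of the double cosets of those $\gamma$ for which $\bar\gamma\in\bar\Pi_i\bar\gamma_0\bar\Pi_j$ holds in $G_n$. Then
$$
\sum_{\gamma\in S_n}\theta_{ij}(\gamma)\neq0\qquad\text{for all large $n$.}
$$
\begin{proof}
The sets $S_n$ decrease. Since $\Pi_i\gamma_0\Pi_j$ is closed in $G$, their intersection $S$ consists of the double cosets contained in $\Pi_i\gamma_0\Pi_j$. By absolute convergence (Proposition~\ref{prop-scattering}) the sums tend to $\sum_{\gamma\in S}\theta_{ij}(\gamma)$.

Let $\gamma\in\Gamma\cap\Pi_i\gamma_0\Pi_j$. Applying $\rho$ we get $\gamma=u\gamma_0v$ with $u\in U_{i,\C}$ and $v\in U_{j,\C}$. The groups $U_{i,\C}$ and $\gamma_0U_{j,\C}\gamma_0^{-1}$ are the unipotent radicals of opposite parabolic subgroups, hence they intersect trivially. Therefore $u$ and $v$ are unique. Since $\gamma$ and $\gamma_0$ are real matrices, so are $u$ and $v$. Thus $\gamma\in U_i\gamma_0U_j$ and $\theta_{ij}(\gamma)=\theta_{ij}(\gamma_0)$.

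We know that $\theta_{ij}(\gamma_0)\neq0$. It follows that $S$ is finite, and that the limit is $|S|\,\theta_{ij}(\gamma_0)\neq0$.
\end{proof}
\end{lemma}

\subsection{Comparison of the Dehn fillings}

\subsubsection{}
After replacing $\Lambda$ by a conjugate in $G$ we may suppose that $g_1=1$, i.e.~$\Pi_1=\Pi_1'$. This normalization is symmetric in $\Gamma$ and $\Lambda$.

\begin{proposition}\label{prop-fillings}
For all large $n$ we have $\Gamma_n=\Lambda_n$ as subgroups of $G_n$, and this subgroup contains $\bar g_1,\dots,\bar g_s$.
\begin{proof}
Fix a large $n$, and let $\Delta\subset G_n$ be the subgroup generated by $\Gamma_n$, $\Lambda_n$ and the $\bar g_i$. Choose a decreasing sequence of open normal subgroups of $G_n$ with trivial intersection. The corresponding quotients $Q_\nu$ are quotients of $\Delta$, because $\Delta$ is dense.

The groups $\bar\Pi_i=\bar P_i\subset\Gamma_n$ and $\bar\Pi'_i=\bar P'_i\subset\Lambda_n$ are finite. Averaging over them, we lift $\epsilon_i$ and $\epsilon'_i$ to self-adjoint idempotents in $\C[\Gamma_n]$ and $\C[\Lambda_n]$, respectively. After choosing bases of the spaces $H_i^\pm$, the formula
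$$
\Theta'_{ij}=\sum_{\gamma\in P_i\backslash\Gamma/P_j}\theta_{ij}(\gamma)\otimes\bar g_i\epsilon_i\bar\gamma\epsilon_j\bar g_j^{-1}
$$
defines a matrix $\Theta'$ over $\ell^1(\Delta)$. Let $\epsilon$ be the diagonal matrix which is $\epsilon'_j$ on $H_j^+$. Then $\Theta'\epsilon=\Theta'$.

We claim that $\Theta'$ is supported on $\Lambda_n$. Choose a finite cell structure on the compact core of $\Lambda\backslash\HH^d$ for which the boundary tori are subcomplexes. An element $\lambda\in\Lambda$ acts on $W\otimes\C[Q_\nu]$ by $\rho(\lambda)\otimes\bar\lambda$. Thus, after choosing lifts of the cells and a basis of $W$, the coboundary on $r$-cochains is given by a matrix $D$ over $\C[\Lambda_n]$ which is independent of $\nu$.

Let $C_i^\bullet$ be the cochain complex of the $i$-th torus with coefficients in $W$. Fix a linear map $C_i^r\to H^r(P'_i,W)\cong H_i$ which sends every cocycle to its class. Given an $r$-cochain with coefficients in $W\otimes\C[Q_\nu]$, we restrict it to the $i$-th torus, multiply by $\epsilon'_i$ in order to obtain an element of $C_i^r\otimes\epsilon_i'\C[Q_\nu]$, apply this linear map, and project to $H_i^\pm$. Taking all $i$ together, we obtain matrices $B^\pm$ over $\C[\Lambda_n]$, independent of $\nu$, with $\epsilon B^+=B^+$. On cocycles, $(B^+,B^-)$ is the restriction map of Proposition~\ref{prop-transport}. By that proposition, conditions (1) and (2) of Proposition~\ref{prop-support} hold for $\Theta'$ and $L=\Lambda_n$. This proves the claim.

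Since $g_1=1$, it follows that
$$
\Theta'_{1j}\,\bar g_j=\sum_{\gamma\in P_1\backslash\Gamma/P_j}\theta_{1j}(\gamma)\otimes\epsilon_1\bar\gamma\epsilon_j
$$
is supported on $\Lambda_n\bar g_j$. Each $\epsilon_1\bar\gamma\epsilon_j$ is a probability measure on $\bar\Pi_1\bar\gamma\bar\Pi_j$. Let $P_1\gamma_0P_j$ be a non-trivial double coset. By Lemma~\ref{lemma-no-cancellation}, the total mass on $\bar\Pi_1\bar\gamma_0\bar\Pi_j$ is non-zero for large $n$, so that this set meets $\Lambda_n\bar g_j$. But $\Lambda_n\bar g_j$ is stable under $\bar\Pi_1$ on the left and under $\bar\Pi_j$ on the right. We conclude that
$$
\bar\gamma_0\in\Lambda_n\bar g_j\qquad\text{for all large $n$.}
$$

Taking $j\neq1$ and $\gamma_0=1$ gives $\bar g_j\in\Lambda_n$. Now take $j=1$, and let $\gamma_0$ run through those elements of a finite generating set of $\Gamma$ which do not lie in $P_1$. Together with $\bar P_1\subset\Lambda_n$ this gives $\Gamma_n\subset\Lambda_n$ for large $n$. The opposite inclusion follows by exchanging the roles of $\Gamma$ and $\Lambda$.
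\end{proof}
\end{proposition}

\subsection{Main theorem}

\begin{thm}\label{thm-main}
Let $\Gamma\subset\Isom(\HH^d)$ and $\Lambda\subset\Isom(\HH^{d'})$ be special lattices, where $d,d'\geq3$ and $d$ is odd. Let $\Phi:\wh\Gamma\to\wh\Lambda$ be an isomorphism. Then $d=d'$, and there is $g\in\wh\Lambda$ such that
$$
g\,\Phi(\Gamma)\,g^{-1}=\Lambda.
$$
In particular, $\Gamma\backslash\HH^d$ and $\Lambda\backslash\HH^{d}$ are isometric.
\begin{proof}
We identify both completions with $G$ via $\Phi$.

First, suppose that $\Gamma$ and $\Lambda$ are toral. By Lemma~\ref{lemma-cusps} we have $d=d'$, and we may assume $g_1=1$. For large $n$, Proposition~\ref{prop-fillings} shows that the identity of $G_n$ restricts to an isomorphism $\varphi_n:\Gamma_n\to\Lambda_n$. It maps $\bar P_i$ onto $\bar g_i^{-1}\bar P_i'\bar g_i$, and $\bar g_i\in\Lambda_n$. Let $\psi:\Gamma\to\Lambda$ be the isomorphism provided by Theorem~\ref{thm-DG}. The sets
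$$
\{g\in G;\ \text{$\psi(\gamma)$ and $g\gamma g^{-1}$ have the same image in $G_n$ for all $\gamma\in\Gamma$}\}
$$
are closed, decrease with $n$, and are non-empty for infinitely many $n$. By compactness they have a common element $g$. Then $\psi(\gamma)=g\gamma g^{-1}$ for all $\gamma$, and $\Lambda=g\Gamma g^{-1}$.

In general, choose an open normal subgroup $G^\circ\subset G$ such that $\Gamma^\circ=\Gamma\cap G^\circ$ and $\Lambda^\circ=\Lambda\cap G^\circ$ are toral. Both are special and have the profinite completion $G^\circ$. By the first case we may assume $\Gamma^\circ=\Lambda^\circ$. Since $G=\Gamma G^\circ$, Lemma~\ref{lemma-normalizer} gives
\begin{equation}\label{eq-normalizer}
N_G(\Gamma^\circ)=\Gamma\cdot N_{G^\circ}(\Gamma^\circ)=\Gamma.
\end{equation}
For the same reason $N_G(\Lambda^\circ)=\Lambda$, hence $\Gamma=\Lambda$. The last statement follows from Mostow--Prasad rigidity.
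\end{proof}
\end{thm}

\begin{corollary}\label{cor-out}
For a special lattice $\Gamma$ of odd dimension $d\geq3$, the natural map $\Out(\Gamma)\to\Out(\wh\Gamma)$ is an isomorphism. In particular, $\Out(\wh\Gamma)$ is finite.
\begin{proof}
Surjectivity is the case $\Lambda=\Gamma$ of Theorem~\ref{thm-main}. If an automorphism of $\Gamma$ is the conjugation by $g\in\wh\Gamma$, then $g$ normalizes $\Gamma^\circ$, and $g\in\Gamma$ by \eqref{eq-normalizer}.
\end{proof}
\end{corollary}

\subsection{Even dimensions and closed manifolds}

\begin{corollary}\label{cor-volume}
Two special lattices of dimensions at least $3$ with isomorphic profinite completions have the same dimension and the same covolume.
\begin{proof}
By passing to corresponding subgroups of finite index we may assume that both are toral. The dimensions agree by Lemma~\ref{lemma-cusps}. If they are odd then Theorem~\ref{thm-main} applies. If they are even then we use the standard argument. By the Gauss--Bonnet formula the covolume is a fixed non-zero multiple of the Euler characteristic, which equals $\sum_j(-1)^j\dim H^j(G,\mathbb F_2)$ by (S1).
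\end{proof}
\end{corollary}

\begin{remark}
We do not prove rigidity in even dimensions, where the horospheres have no middle cohomology and the operator $\Theta$ does not exist. For closed manifolds there is no boundary at all, and our method gives no information, even on the volume.
\end{remark}

\end{document}
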